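\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\zp{\ZZ_p}
\def\OO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cZ{\mathcal{Z}}
\def\eps{\varepsilon}
\def\cusp#1#2{\langle #1,#2\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Greenberg's pseudo-null conjecture\\ in the cyclotomic tower}
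\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{intro}

The subject of this paper is the size of class groups in the compositum of all $\zp$-extensions of a cyclotomic field. Let $p$ be a prime. For an algebraic extension $F$ of $\QQ$, let $X_F$ denote the Galois group of the maximal unramified abelian pro-$p$ extension of $F$. If $K$ is a number field and $\tilde K$ is the compositum of its $\zp$-extensions, then $X_{\tilde K}$ is a finitely generated torsion module over $\zp[[\Gal(\tilde K/K)]]$. Greenberg \cite[Conjecture 3.5]{Gr} has conjectured that it is pseudo-null, meaning that its support has codimension at least two.

For $K=\QQ(\mu_p)$ with $p$ irregular, the first cases were obtained by McCallum \cite{Mc}, assuming Vandiver's conjecture, index of irregularity one, and a condition on units. Marshall \cite{Mar} carried results of this kind up the cyclotomic tower. McCallum and Sharifi \cite[Section 10]{MS} deduced the conjecture from the cyclicity of the $p$-class group and the nonvanishing of a cup product of cyclotomic $p$-units. Sharifi \cite{Sh08} later used cup products to verify it for $\QQ(\mu_p)$ with $p<1000$. There are also criteria for fields in which $p$ splits completely \cite{Fu,Ya}; see \cite{NQD} for further results. All of these have hypotheses on class groups or units that must be checked for the field and prime at hand.

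We prove the following statement, which has no such hypotheses (Theorem~\ref{main}):
\begin{quote}
\emph{For every odd prime $p$ and every $N\ge 1$, Greenberg's conjecture holds at $p$ for $\QQ(\mu_{Np^n})$ for all sufficiently large $n$.}
\end{quote}
In particular, we assume neither Vandiver's conjecture nor the finiteness of the unramified Iwasawa module of the real subfield, and there may be any number of primes above $p$. The method gives no explicit bound on $n$, and it does not settle the conjecture for $\QQ(\mu_p)$ itself.

As in \cite{MS}, the point is to show that certain products of cyclotomic $p$-units are nonzero. Let $K_\infty=\QQ(\mu_{Np^\infty})$, and let $L$ be obtained from $K_\infty$ by adjoining the $p$-power roots of cyclotomic $p$-units. In Section~\ref{kummer}, we show that if the conjecture fails in every layer, then some nonzero class $c$ in the first cohomology of $K_\infty$, trivialized at the primes above $p$, deforms in all directions of $\Gal(L/K_\infty)$ (Proposition~\ref{persist}). We may take $c$ to be an eigenvector for $\Gal(K_\infty/\QQ)$, and so either odd or even. Section~\ref{trace} sets up the reciprocity law by which $c$ is evaluated on Frobenius elements.

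In Section~\ref{minus}, we exclude odd classes using cup products (Theorem~\ref{odd}). The argument combines the Euclidean algorithm for transfers of symbols \cite{RT} with the auxiliary primes of Thaine and Kolyvagin \cite{Th,Ko}. The same use of the Euclidean algorithm underlies the Eisenstein cocycle of Sharifi and Venkatesh \cite{SV} and the norm relations of Lecouturier and Wang \cite{LW}.

Even classes are the main difficulty. They arise from the plus part of the class group and from the splitting of $p$ in the real subfield. A cup product of two real units cannot detect them, for reasons of parity, and one has to go to second order. That higher order terms in Kummer extensions are governed by Massey products is an idea of Sharifi \cite{Sh07}, developed in \cite{LLSWW}. We construct the triple products we need over a rational function field $F(t)$ and then specialize $t$ to roots of unity.

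Section~\ref{symbols} contains the algebraic input: certain triple symbols in $F(t)$ vanish as a consequence of relations of degree two among cyclotomic polynomials (Theorem~\ref{cubic}). The proof adapts Milnor's computation of the $K$-theory of $F(t)$ \cite{Mi}, and reduces to the fact that $2+\langle 2\rangle$ never agrees with $T_2$ on a nonzero cusp form of weight two and odd level. The dictionary between symbols of cyclotomic units and modular symbols is due to Goncharov \cite{Go}, Busuioc \cite{Bu}, and Sharifi \cite{Sh11}. In Section~\ref{plus}, we deduce an identity that holds at every element of the Galois group (Proposition~\ref{identity}), and it excludes even classes (Theorem~\ref{even}).

In Section~\ref{greenberg}, we prove the main theorem. As an application, $\QQ(\mu_{p^n})$ has, for large $n$, infinitely many $\zp$-extensions in which the $p$-part of the class number is bounded (Corollary~\ref{bounded}).

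\section{The Kummer extension of the cyclotomic $p$-units}\label{kummer}

Fix an odd prime $p$ and a positive integer $N$ prime to $p$. We view $\overline\QQ$ inside $\mathbb C$ and use $\zeta_{p^r}=e^{2\pi i/p^r}$ to give $\zp(1)$ a generator. Let $\iota$ be complex conjugation and $\eps$ the $p$-adic cyclotomic character. Let $E$ be a finite extension of $\QQ_p$, enlarged when necessary, with ring of integers $\OO$. Homomorphisms and cochains on profinite groups are continuous.

For $1\le n\le\infty$, set $K_n=\QQ(\mu_{Np^n})$. Let $\Omega$ be the maximal extension of $K_1$ unramified outside $p$, and set
\[
\cG=\Gal(\Omega/\QQ),\quad G_n=\Gal(\Omega/K_n),\quad G=G_\infty,\quad \cZ=\cG/G,\quad \Gamma_n=G_n/G .
\]
We write $\Gamma=\Gamma_1$, so that $\cZ=\Gal(K_1/\QQ)\times\Gamma$. Let $\Sigma$ be the profinite set of primes of $\Omega$ above $p$, on which $\cG$ acts transitively, and fix $s_0\in\Sigma$.

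Call $\zeta\in\mu_{Np^n}$ \emph{admissible} if $p$ divides its order. In that case $1-\zeta$ is a $p$-unit, and by the distribution relation it is the norm to $K_n$ of a $p$-unit of $K_{n'}$ for every $n'\ge n$. Set
\[
\nu(x)=(1-x)(1-x^{-1}).
\]
Let $\cC_n$ be the group of positive real numbers generated by the $\nu(\zeta)$ with $\zeta\in\mu_{Np^n}$ admissible, and let $\cC=\bigcup\cC_n$. Set
\[
L=K_\infty(\cC^{1/p^\infty}),\qquad H=\Gal(L/K_\infty).
\]
Each $a\in\cC\otimes\OO$ has a Kummer character $\kappa_a\colon H\to\OO$, which we also view on $G$. It satisfies
\begin{equation}\label{kappaaction}
\sigma\kappa_a=\eps(\sigma)^{-1}\kappa_{\sigma a},\qquad \sigma\in\cZ .
\end{equation}
In particular, $\iota$ acts on $H$ by $-1$. Hence the centralizer of $\iota$ in $\Gal(L/\QQ)$ maps isomorphically to $\cZ$, and we use it to write $\Gal(L/\QQ)=H\rtimes\cZ$. This copy of $\cZ$ permutes the real $p$-power roots of elements of $\cC$.

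For each $f\mid N$, choose roots of unity $t_{f,n}$ of order $fp^n$ with $t_{f,n+1}^p=t_{f,n}$. The $\nu(t_{f,n})$ are norm compatible, and we obtain a $\cZ$-equivariant injection
\begin{equation}\label{embedding}
H\hookrightarrow P=\bigoplus_{f\mid N}\zp[[\cZ]](1),\qquad
h\mapsto\Bigl(\lim_n\sum_{\sigma\in\Gal(K_n/\QQ)}\kappa_{\sigma\nu(t_{f,n})}(h)\,\sigma\Bigr)_f .
\end{equation}
The module $P$ is free of finite rank over $\zp[[\Gamma]]$. Let $H_n$ be the image of $H$ in the coinvariants $P_{\Gamma_n}$, and let $L_n\subset L$ be the field with $\Gal(L_n/K_\infty)=H_n$. Then $L_n$ is Galois over $\QQ$, and $\Gal(L_n/K_n)=H_n\times\Gamma_n$ is a free $\zp$-module of finite rank. Thus $L_n\subseteq\tilde K_n$.

Set $R_n=\zp[[H_n]]$ and $R=\zp[[H]]=\varprojlim R_n$. Let $I^d$ be the closure of the $d$th power of the augmentation ideal $I$ of $R$.

\begin{lemma}\label{notorsion}
For $d\ge1$, the module $I^d/I^{d+1}$ has no nonzero $\Gamma$-stable submodule that is finitely generated over $\zp$.
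\end{lemma}

\begin{proof}
We have $I^d/I^{d+1}=\varprojlim\Sym^dH_n$. Symmetrization embeds this in $\varprojlim (P_{\Gamma_n})^{\otimes d}$, which is free over the domain $\zp[[\Gamma^d]]$. Here $\Gamma$ acts diagonally, and a monic polynomial in a generator of the diagonal is nonzero in $\zp[[\Gamma^d]]$.
\end{proof}

Let $\psi\colon\cZ\to\OO^\times$ be an even character, and let $f$ be the prime-to-$p$ part of its conductor. Integrating $\psi$ against the $f$-component of \eqref{embedding} gives a homomorphism
\[
\kappa_\psi=\lim_n\sum_{\sigma\in\Gal(K_n/\QQ)}\psi(\sigma)\kappa_{\sigma\nu(t_{f,n})}\colon H\to\OO ,
\]
where $\psi$ is evaluated on any lift of $\sigma$. By \eqref{kappaaction}, the group $\cZ$ acts on $\kappa_\psi$ by $(\psi\eps)^{-1}$.

By a \emph{wild character} we mean a nontrivial Dirichlet character $\chi$ whose order and conductor $q=p^j$ are powers of $p$. We view it as a function on primitive $q$th roots of unity by $\chi(t_{1,j}^k)=\chi(k)$, and set
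\begin{equation}\label{udef}
u=u_\chi=\sum_\eta\chi(\eta)\,\nu(\eta)\in\cC\otimes\OO .
\end{equation}
Here and below, $\eta$ runs over the primitive $q$th roots of unity. We have $\sigma u=\chi(\sigma)^{-1}u$ and $\kappa_\chi=\varphi(N)\kappa_u$. Let $H_0\subseteq H$ be the decomposition group of $s_0$.

\begin{lemma}\label{nonzero}
Let $\psi$ be even. For all but finitely many wild characters $\chi$, the restriction of $\kappa_{\psi\chi}$ to $H_0$ is nonzero. Moreover, $H_0$ is not finitely generated over $\zp$.
\end{lemma}

\begin{proof}
Let $\theta$ be the product of the $\Gal(K_1/\QQ)$-component of $\psi$ with a wild character of conductor $p^2$. It is even of conductor $fp^2$, and $\kappa_\theta=\kappa_a$ for $a=\sum\theta(\sigma)\sigma\nu(t_{f,2})$. Suppose that $\kappa_a$ vanishes on $H_0$. As $H^1(\Gamma_2,E(1))=0$, the element $a$ then has trivial Kummer class with $E$-coefficients over the completion of $K_2$ at $s_0$. So its $p$-adic logarithm vanishes. But this logarithm is a nonzero multiple of $L_p(1,\theta^{-1})$, which is nonzero by Brumer's theorem \cite[Theorem 5.18 and Corollary 5.30]{Wa}.

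Thus $\kappa_\theta(h)\ne0$ for some $h\in H_0$. The numbers $\kappa_{\psi\chi}(h)$ and $\kappa_\theta(h)$ are values of a single element of $\OO[[\Gamma]]$ at characters of $\Gamma$, so the first assertion follows from Weierstrass preparation. Since $K_\infty/K_1$ is totally ramified above $p$, the nonzero group $H_0$ is $\Gamma$-stable. Now apply Lemma~\ref{notorsion} to $I/I^2=H$.
\end{proof}

We turn to class groups. Let $D$ be the kernel of the degree map $\zp[[\Sigma]]\to\zp$. For $K_1\subseteq F\subseteq\Omega$, let $M_F$ be the module of $\Gal(\Omega/F)$-coinvariants of $D$. Taking homology gives an exact sequence
\begin{equation}\label{Mseq}
0\to X'_F\to M_F\to\zp[[\Sigma_F]]\to\zp\to0 ,
\end{equation}
where $\Sigma_F$ is the set of primes of $F$ above $p$ and $X'_F$ is the quotient of $X_F$ by their decomposition groups. By the theorem of Ferrero and Washington \cite{FW}, $M_{K_\infty}$ is finitely generated over $\zp$. Hence $M=M_L$ is finitely generated over $R$, and $M_{L_n}=M\otimes_RR_n$. Our goal is to show that $M_{L_n}$ is $R_n$-torsion for some $n$.

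Set $D^*=\Hom(D,E)$. Let $\cP_k=\Hom(R/I^{k+1},E)$, the space of polynomial functions $H\to E$ of degree at most $k$. The group $\cG$ acts on the set $H=\Gal(L/\QQ)/\cZ$, and so on $\cP_k$ by $(gF)(h)=F(g^{-1}h)$. For example, if $\kappa\in\Hom(H,E)$ and $g\in G$, then $g\kappa=\kappa-\kappa(g)$.

\begin{proposition}\label{persist}
Suppose that no $M_{L_n}$ is $R_n$-torsion. Then, for suitable $E$, there are a character $\xi\colon\cZ\to\OO^\times$ and an $E$-linear map $\Phi\colon\cP_2\to D^*$ with the following properties.
\begin{enumerate}
\item[(a)] $\Phi$ is $G$-equivariant and takes $\OO$-valued functions to $\OO$-valued homomorphisms.
\item[(b)] The element $c=\Phi(1)$ is nonzero, and $gc=\xi(g)c$ for all $g\in\cG$.
\item[(c)] If $\xi$ is even, then $g\Phi(F)=\xi(g)\Phi(gF)$ for all $g\in\cG$ and $F\in\cP_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r>0$ be the least of the ranks of the $M_{L_n}$, attained at $n_1$. Choose a surjection $R^s\to M$. Choose $s-r$ linearly independent relations for $M_{L_{n_1}}$ and lift them to relations for $M$. These show that $M_{L_n}$ has rank $r$ for all $n\ge n_1$. Taking determinants against them defines nonzero alternating $r$-linear forms $\alpha_n\colon M_{L_n}^r\to R_n$, compatible under reduction.

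The module of all such forms on $M_{L_n}$ is reflexive of rank one over the factorial ring $R_n$, so it is free on a generator $\omega_n$. Write $\alpha_n=a_n\omega_n$, and write the reduction of $\omega_{n+1}$ as $b_n\omega_n$. Then $a_n$ is $b_n$ times the reduction of $a_{n+1}$. Since $a_{n_1}\neq0$ has finitely many prime factors, the image of $b_n$ in $R_{n_1}$ is a unit for large $n$, and then so is $b_n$. After rescaling, the $\omega_n$ for large $n$ are compatible and define a nonzero form $\omega\colon M^r\to R$.

An element of $\cZ$ multiplies each $\omega_n$ by a unit, hence multiplies $\omega$ by a unit. The ideal $J$ generated by the values of $\omega$ is therefore nonzero, finitely generated and $\cZ$-stable. If $d$ is maximal with $J\subseteq I^d$, then Lemma~\ref{notorsion}, applied to the image of $J$ in $I^d/I^{d+1}$, forces $d=0$. So there are $m_1,\dots,m_r\in M$ with $\delta=\omega(m_1,\dots,m_r)\notin I$. Define $\phi_i\colon M\to R$ by replacing $m_i$ with a variable in this expression. Every $\phi\in\Hom_R(M,R)$ satisfies
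\begin{equation}\label{cramer}
\delta\phi=\sum_i\phi(m_i)\phi_i ,
\end{equation}
as one checks over the fraction field of $R_n$ for large $n$, where the $m_i$ form a basis.

Let $\cM=\Hom_R(M,R)\otimes E$, and let $\cM_k$ be its image in $\Hom_R(M,R/I^{k+1})\otimes E$. The space $\cM_0$ is finite-dimensional, and it is nonzero since $\phi_1(m_1)=\delta$. If $\iota$ has the eigenvalue $-1$ on $\cM_0$, choose $\phi\in\cM$ whose image in $\cM_0$ is an eigenvector for $\cZ$ with odd character $\xi$. Otherwise $\iota$ acts trivially on $\cM_0$. By \eqref{cramer}, the kernel of $\cM_1\to\cM_0$ lies in $H\otimes\cM_0$, where $\iota$ acts by $-1$. Hence the plus part $\cM_1^+$ is isomorphic to $\cM_0$, and we choose $\phi\in\cM$ whose image in $\cM_1$ is an eigenvector for $\cZ$ with even character $\xi$.

In either case, scale $\phi$ to take values in $R\otimes\OO$, and let $\Phi(F)$ be the composite of $D\to M$, $\phi$ and $F$.
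\end{proof}

In Sections~\ref{minus} and~\ref{plus}, we will show that no pair $(\xi,\Phi)$ has these three properties.

\section{A reciprocity law}\label{trace}

Fix $r\ge1$ and set $\OO_r=\OO/p^r$. Let $\cF$ be the module of locally constant functions $\Sigma\to\OO_r$, and let $\cI=\Hom(D,\OO_r)$. We have an exact sequence
\begin{equation}\label{Fseq}
0\to\OO_r\to\cF\to\cI\to0 .
\end{equation}
Let $n$ be finite. By Shapiro's lemma, $H^2(G_n,\cF(1))$ is the direct sum of the groups $H^2(\,\cdot\,,\OO_r(1))$ of the decomposition groups at the primes of $K_n$ above $p$. Adding the local invariants gives a map $H^2(G_n,\cF(1))\to\OO_r$, which kills the image of $H^2(G_n,\OO_r(1))$ by global reciprocity. As $G_n$ has $p$-cohomological dimension at most $2$ \cite[Proposition 8.3.18]{NSW}, it descends to
\[
\tr_n\colon H^2(G_n,\cI(1))\to\OO_r .
\]
Local invariants are preserved by corestriction, so $\tr_n\circ\cor=\tr_{n'}$ for $n'\ge n$.

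If $\phi$ in $\cI$ or $D^*$ is fixed by $g\in\cG$, then
\[
\phi[g]=\phi(gs-s)
\]
does not depend on $s\in\Sigma$. It is a homomorphism on the stabilizer of $\phi$, and $(h\phi)[hgh^{-1}]=\phi[g]$ for $h\in\cG$.

Let $\lambda\nmid p$ be a prime of $K_n$. We choose a prime of $\overline\QQ$ above it, with arithmetic Frobenius $\Fr_\lambda\in G_n$. If $B$ is a $p$-adic or $p$-primary module unramified at $\lambda$, a $1$-cocycle $z$ with values in $B(1)$ restricts on inertia to a homomorphism $\zp(1)\to B(1)$. This is an element of $B$ fixed by $\Fr_\lambda$, the \emph{residue} $\partial_\lambda z$. The same definition applies to a cochain $z$ whose coboundary is inflated from a normalized cocycle of $G_n$, since locally at $\lambda$ such a $z$ differs from a cocycle by an unramified cochain.

\begin{lemma}\label{reciprocity}
Let $\theta$ be a normalized $2$-cocycle of $G_n$ with values in $\cI(1)$. Suppose that its inflation to $\Gal(\overline\QQ/K_n)$ is a coboundary $dz$. Then
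\[
\tr_n\theta=\pm\sum_{\lambda\nmid p}(\partial_\lambda z)[\Fr_\lambda].
\]
\end{lemma}

\begin{proof}
After changing $z$ by a cochain of $G_n$, we may lift $\theta$ to a cocycle $\theta'$ of $G_n$ with values in $\cF(1)$. Lift $z$ to a cochain $z'$. Then $\beta=\theta'-dz'$ is a cocycle with values in $\OO_r(1)$, and the sum of its invariants above $p$ is $\tr_n\theta$.

At $\lambda\nmid p$, the cocycle $\theta'$ is the coboundary of an unramified cochain. So $-\beta$ is locally the image, under the connecting map of \eqref{Fseq}, of a class with residue $\partial_\lambda z$. Up to sign, this map is cup product with the unramified cocycle $g\mapsto gs_0-s_0$ with values in $D$. By the formula for the tame local duality pairing, the invariant of $\beta$ at $\lambda$ is $(\partial_\lambda z)[\Fr_\lambda]$, up to a sign independent of $\lambda$. The invariants of $\beta$ sum to zero.
\end{proof}

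\begin{lemma}\label{universal}
Let $B$ be a finite $\OO_r[G_n]$-module with a submodule $B_0$. Let $\Phi\colon B\to\cI$ be $G$-equivariant, and $G_n$-equivariant on $B_0$. Suppose that $b\in H^1(G_n,(B/B_0)(1))$ is a corestriction from $G_{n'}$ for every finite $n'\ge n$, and let $\delta b\in H^2(G_n,B_0(1))$ be its coboundary. Then $\tr_n\Phi_*\delta b=0$.
\end{lemma}

\begin{proof}
The stabilizer of $\Phi$ in $G_n$ is open and contains $G$, so it contains some $G_{n'}$. Write $b=\cor b'$. Then $\Phi_*\delta b'=0$, since $\delta b'$ dies in $H^2(G_{n'},B(1))$. Hence $\tr_n\Phi_*\delta b=\tr_{n'}\Phi_*\delta b'=0$.
\end{proof}

\section{Cup products and odd classes}\label{minus}

Let $(\xi,\Phi)$ have the properties in Proposition~\ref{persist}. Fix $r$, and take $n\ge r$ so large that $\xi\equiv1\pmod{p^r}$ on $\Gamma_n$. Then $c$ defines a $G_n$-equivariant map $\ZZ/p^r\ZZ\to\cI$. We use Tate's identification \cite{Ta} of $K_2\otimes\zp$ of a ring of $S$-integers, for $S$ containing the primes above $p$, with $H^2(\,\cdot\,,\zp(2))$. Trivializing one twist by $\zeta_{p^r}$, we obtain
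\[
\tau_n\colon K_2(\OO_{K_n}[1/p])\to H^2(G_n,\ZZ/p^r\ZZ(1))\xrightarrow{c}H^2(G_n,\cI(1))\xrightarrow{\tr_n}\OO_r .
\]
These maps are compatible with transfer, which we denote by $\Tr$.

\begin{lemma}\label{tau}
\begin{enumerate}
\item[(i)] If $\zeta,\zeta'\in\mu_{Np^n}$ are admissible, then $\tau_n\{1-\zeta,1-\zeta'\}=0$.
\item[(ii)] If $y\in K_2(K_n)$ has tame symbol $\zeta_{p^r}^{k_\lambda}$ at each $\lambda\nmid p$, then
\[
\tau_n(p^ry)=\pm\sum_\lambda k_\lambda\,c[\Fr_\lambda].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the extension of $\OO_r$ by $B_0=\OO_r$ defined by the Kummer character of $1-\zeta$. On $G$, this character is $\frac12\kappa_{\nu(\zeta)}$. So $\Phi$, applied to $1$ and $\frac12\kappa_{\nu(\zeta)}$, extends $c\colon B_0\to\cI$ to a $G$-equivariant map on $B$. Part (i) is Lemma~\ref{universal} for the Kummer class of $1-\zeta'$.

For (ii), represent $y$ by a $\zp(2)$-valued cocycle $\upsilon$, and $p^ry$ by a cocycle $\theta$ of $G_n$. Write $\theta-p^r\upsilon=dz$, so that $\theta\equiv dz\pmod{p^r}$. At $\lambda$, we have $\theta=dz'$ with $z'$ unramified, and the Bockstein of $z-z'$ modulo $p^r$ is $-\upsilon$. Under the residue maps, the Bockstein becomes, up to sign, the inclusion of $\mu_{p^r}$ in the multiplicative group of the residue field. Hence $\partial_\lambda z=\pm k_\lambda$, with a sign independent of $\lambda$, and Lemma~\ref{reciprocity} applies.
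\end{proof}

\begin{lemma}\label{euclid}
Let $\ell\nmid 2Np$ be prime, and let $\zeta,\zeta'$ be primitive $\ell$th roots of unity. Let $\eta\ne1$ lie in $\mu_{p^n}$, and let $f\mid N$. Then
\[
\tau_n\Tr_{K_n(\mu_\ell)/K_n}\{1-\zeta t_{f,n},\,1-\zeta'\eta\}=0 .
\]
\end{lemma}

\begin{proof}
If $p^{n'-n}\equiv1\pmod\ell$, then $1-\zeta t_{f,n}$ is the norm of $1-\zeta t_{f,n'}$. We may therefore take $n$ as large as we like, keeping $\eta$ fixed.

Write $\zeta'=\zeta^{-b}$ with $0<b<\ell$, and let $t$ be an indeterminate. Starting from $x_0=t^\ell$ and $x_1=\eta t^b$, run the Euclidean algorithm on the exponents of $t$. This gives monomials $x_{i+1}=x_{i-1}x_i^{-a_i}$ of decreasing degrees, ending with the constant $x_{k+1}=\eta^{\pm\ell}$. In $K_2(K_n(t))$, we have
\begin{equation}\label{euclideq}
\Tr\{1-\zeta t,1-\zeta'\eta\}=\sum_{i=0}^k\{1-x_i,1-x_{i+1}\}-\{1-t,1-\eta\}.
\end{equation}
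Indeed, no two consecutive $x_i$ equal $1$ at the same point, and $x_{i+1}=x_{i-1}$ at any point where $x_i=1$. So the only tame symbols of the sum on the affine line come from the zeros of $1-x_0$, and the two sides have the same tame symbols. Their difference lies in $K_2(K_n)$ by \cite[Theorem 2.3]{Mi}, and it vanishes on setting $t=0$.

For large $n$, each $x_i$ is admissible at $t=t_{f,n}$. Specialize \eqref{euclideq} there and apply Lemma~\ref{tau}(i).
\end{proof}

\begin{theorem}\label{odd}
No pair $(\xi,\Phi)$ as in Proposition~\ref{persist} has $\xi$ odd.
\end{theorem}

\begin{proof}
Suppose that $\xi$ is odd, and let $f$ be the prime-to-$p$ part of its conductor. By Lemma~\ref{nonzero}, there is a wild character $\chi$, say of conductor $q$, such that $\kappa_1=\kappa_u$ and $\kappa_2=\kappa_{\xi\eps^{-1}\chi^{-1}}$ are nonzero. We first show that
\begin{equation}\label{oddproduct}
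\kappa_1(g)\kappa_2(g)c[g]=0,\qquad g\in G .
\end{equation}

Take $r$ and $n$ as above, with $q\mid p^n$. Let $t=t_{f,n}$, and let $\eta$ have order $q$. Let $\ell\equiv1\pmod{Np^n}$ be prime, with a primitive root $\varrho$. Let $\zeta$ have order $\ell$, and let $\delta\colon\zeta\mapsto\zeta^\varrho$ generate $\Gal(K_n(\mu_\ell)/K_n)$. The units $v=1-\zeta t$ and $v'=1-\zeta\eta$ have norm $1$ to $K_n$. Write $v=\gamma^{\delta-1}$ by Hilbert's Theorem 90. Since $(\delta-1)\sum_{i=0}^{\ell-2}i\delta^i$ is $\ell-1$ minus the norm element, we have
\[
\sum_{i=0}^{\ell-2}i\Tr\{v,\delta^{i+1}v'\}=-(\ell-1)\Tr\{\gamma,v'\}.
\]
By Lemma~\ref{euclid}, this element is killed by $\tau_n$.

The valuation of $\gamma$ is constant on the primes above a given prime of $K_n$. As $v'$ has norm $1$, the tame symbols of $\Tr\{\gamma,v'\}$ are trivial away from $\ell$. A prime $\lambda\mid\ell$ is totally ramified in $K_n(\mu_\ell)$. The tame symbol there is $(1-\eta)^{m_\lambda}$ (or its inverse, according to convention), where $m_\lambda$ is the valuation of $\gamma$ above $\lambda$. Reducing $v=\gamma^{\delta-1}$ gives
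\begin{equation}\label{mlambda}
\varrho^{m_\lambda}\equiv1-t\pmod\lambda .
\end{equation}
Lemma~\ref{tau}(ii), with $y=\frac{\ell-1}{p^r}\Tr\{\gamma,v'\}$, now yields
\begin{equation}\label{oddsum}
\sum_{\lambda\mid\ell}m_\lambda\,\kappa_{1-\eta}(\Fr_\lambda)\,c[\Fr_\lambda]\equiv0\pmod{p^r},
\end{equation}
where $\kappa_{1-\eta}$ is the Kummer character modulo $p^r$ on $G_n$.

Given $g\in G$, use the Chebotarev density theorem to choose $\ell$ and $\lambda_0\mid\ell$ such that $\Fr_{\lambda_0}$ agrees with $g$ on a large finite Galois extension of $\QQ$ in $\Omega$. Write $\varrho^{(\ell-1)/p^r}\equiv\zeta_{p^r}^{i_0}\pmod{\lambda_0}$, with $i_0$ prime to $p$. For $\lambda=\sigma^{-1}\lambda_0$, the corresponding exponent is $\eps(\sigma)^{-1}i_0$. By \eqref{kappaaction} and \eqref{mlambda}, the three factors in \eqref{oddsum} are then congruent to
\[
\frac{\kappa_{\sigma\nu(t)}(g)}{2i_0},\qquad\frac{\kappa_{\sigma\nu(\eta)}(g)}{2\eps(\sigma)},\qquad\xi(\sigma)c[g].
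\]
Multiplying \eqref{oddsum} by $\chi(\eta)$ and summing over $\eta$ gives \eqref{oddproduct} modulo $p^r$. As $r$ was arbitrary, \eqref{oddproduct} holds.

The three factors in \eqref{oddproduct} are homomorphisms $G\to E$, and the first two are nonzero. Hence $c[g]=0$ for all $g\in G$. It follows that $c(s-s')=\bar c(s)-\bar c(s')$ for a function $\bar c$ on the finite set $\Sigma_{K_\infty}$, which we normalize to have sum zero. Then $\bar c$ is an eigenvector with character $\xi$, so $\bar c(\iota s_0)=-\bar c(s_0)\ne0$.

For $\kappa\in\Hom(H,E)$ and $g\in G$, set
\[
\beta(g)=\Phi(\kappa)(gs-s)-\bar c(s)\kappa(g).
\]
By the $G$-equivariance of $\Phi$, this is independent of $s\in\Sigma$, and it is therefore a homomorphism in $g$. If $g$ fixes $s_0$, then taking $s=s_0$ and $s=\iota s_0$ shows that
\[
\beta(g)+\beta(\iota g\iota)=-2\bar c(s_0)\kappa(g).
\]
Thus, on the stabilizer of $s_0$, every $\kappa$ agrees with an element of $\Hom(G,E)^+$. The latter space is finite-dimensional, since the $p$-ramified Iwasawa module of the cyclotomic $\zp$-extension of a totally real field is torsion \cite[Chapter XI, \S3]{NSW}. So finitely many $\kappa_a$ separate the points of $H_0$, contradicting Lemma~\ref{nonzero}.
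\end{proof}

\section{Relations among symbols of cyclotomic polynomials}\label{symbols}

Fix a wild character $\chi$ of conductor $q$ with $\chi(2)\ne1$, and let $u$ be as in \eqref{udef}. Let $q'\ge q$ be a power of $p$, let $F=\QQ(\mu_{q'})$, and let $t$ be an indeterminate. Consider the groups
\[
C_0=\mu_{q'},\qquad C=\mu_{2q'},\qquad T_0=C_0\times t^\ZZ,\qquad T=C\times t^\ZZ .
\]
In this section we write them \emph{additively}. Thus $\eta+at$ stands for the monomial $\eta t^a$, of degree $a$, and $e$ stands for $-1$. We write $T/y$ for $T/\ZZ y$.

Let $V$ be the subspace of $F(t)^\times\otimes E$ spanned by the $\nu(x)$ with $x\in T_0-\{0\}$. Let $\cR\subset\bigwedge^2V$ be the subspace on which the tame symbols at all closed points of $\mathbb G_m$ vanish. We aim to show that $u\wedge\nu(at)\wedge\nu(bt)$ lies in $\cR\wedge V$. It is essential for the application that the constants in $V$ are cyclotomic $p$-units. In particular, we must avoid $\nu(e)=4$.

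We work first with formal symbols. Let $Z$ be an abelian group with a unique element $e$ of order $2$. Let $A(Z)$ be the graded quotient of the exterior $E$-algebra on symbols $[x]$, for $x\in Z-\{0\}$, by the relations
\begin{align}
&[-x]=[x],\label{R1}\\
&[2x]=[x]+[x+e] &&(x\ne0,e),\label{R2}\\
&[x][x']+[x'][x'']+[x''][x]=0 &&(x+x'+x''=0).\label{R3}
\end{align}
Note that the left side of \eqref{R3} is $([x]-[x''])([x']-[x''])$. If $e\notin2Z$, we define $A^\circ(Z)$ in the same way, but omit the generator $[e]$ and all relations in which it occurs. Subscripts denote graded pieces.

Sending $[x]$ to $\nu(x)$ defines a homomorphism
\begin{equation}\label{realize}
A^\circ(T)\to\textstyle\bigwedge V/(\cR).
\end{equation}
Indeed, \eqref{R1} and \eqref{R2} hold for $\nu$, and the latter shows that $\nu(x)\in V$ for all $x\ne0,e$. For \eqref{R3}, use the factored form. At a point where only $\nu(x)$ vanishes, the second factor has the value $1$. At a point where all three vanish, both factors are units.

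We begin with finite groups. Let $Z=Z_0\oplus\ZZ e$, with $Z_0$ cyclic of odd order. Let $\cE$ be the $E$-space on symbols $\cusp{x}{x'}$, with $x,x'\in Z_0$, subject to
\[
\cusp{x}{x'}=\cusp{-x}{x'}=\cusp{x}{-x'}=\cusp{x}{x'+x}.
\]
Let $\bar\cE$ be its quotient by the relations $\cusp{2x}{x'}=\cusp{x}{x'}$. For nonzero $x,x'\in Z_0$, we call $\cusp{x}{x'}-\cusp{x'}{x}$ the \emph{boundary} of $[x][x']$.

\begin{lemma}\label{finite}
The map $A_2^\circ(Z)\to A_2(Z)$ is an isomorphism. A linear combination of products $[x][x']$, with $x,x'\in Z_0-\{0\}$, vanishes in $A_2(Z)$ if its boundary vanishes in $\bar\cE$.
\end{lemma}

\begin{proof}
By \eqref{R2}, the space $A_1^\circ(Z)$ has a basis indexed by $(Z_0-\{0\})/\pm1$, and $A_1(Z)=A_1^\circ(Z)\oplus E[e]$. The relations \eqref{R3} that involve $[e]$ read
\[
[e]([2x]-2[x])=[x][2x],\qquad x\in Z_0-\{0\}.
\]
Since $[x]\mapsto[2x]-2[x]$ is an automorphism of $A_1^\circ(Z)$, their only effect is to eliminate $[e]A_1^\circ(Z)$. This proves the first assertion.

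Let $\mathcal B$ be the quotient of $\bigwedge^2A_1^\circ(Z)$ by the relations \eqref{R3} with all entries in $Z_0$. Decompose it according to the order $d$ of the subgroup generated by $x$ and $x'$. By Manin's presentation \cite{Man}, the $d$th summand is the span of the Manin symbols with two nonzero entries in the plus quotient of $H_1(X_1(d),\text{cusps};E)$. (The three-term relations with a zero entry follow from the symmetries.) Our boundary is the usual one, so its kernel in $\mathcal B$ lies in the homology of the closed curves $X_1(d)$.

By \cite{Me}, the Hecke operator $T_2$ acts on $\mathcal B$ by
\[
T_2([x][x'])=[2x][x']+[x][2x']+[2x][x+x']+[x+x'][2x']
\]
if $x+x'\ne0$, and $\langle2\rangle([x][x'])=[2x][2x']$. The remaining relations of $A_2^\circ(Z)$ are those for the triples $(x+e,x'+e,-x-x')$. Expanding by \eqref{R2}, they become $(T_2-2-\langle2\rangle)([x][x'])=0$. So $A_2(Z)$ is the cokernel of $\mathcal T=T_2-2-\langle2\rangle$ on $\mathcal B$.

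On a cuspidal eigenform of weight $2$ and odd level, we have $T_2=\alpha+\beta$ and $2\langle2\rangle=\alpha\beta$ with $|\alpha|=|\beta|=\sqrt2$ \cite[Theorem 8.2]{De}. There $\mathcal T=-\frac12(\alpha-2)(\beta-2)\ne0$, so $\mathcal T$ is invertible on the kernel of the boundary map $\mathcal B\to\cE$.

Let $\sigma_1$ and $\sigma_2$ be the automorphisms of $\cE$ that double the first and second entries. The displayed formula shows that $T_2$ acts on boundaries by $2\sigma_1+\sigma_2$, so $\mathcal T$ acts by $-(\sigma_1-1)(\sigma_2-2)$. As the $\sigma_i$ commute and have finite order, this operator on $\cE$ is semisimple with cokernel $\bar\cE$. Hence $\mathcal B/\mathcal T\mathcal B$ injects into $\bar\cE$.
\end{proof}

Next we define residues. Let $Y$ be the set of $y\in T-2T$ of positive degree. For $y\in Y$, the group $C$ injects into $T/y$, and $e$ is the only element of order $2$ there. Adjoin to $A(T/y)$ an anticommuting variable $\pi$ of degree one. Let $\bar x$ denote the class of $x$ and $v_2$ the $2$-adic valuation, and set
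\[
\Theta_y[x]=[\bar x]\quad(x\notin\ZZ y),\qquad\Theta_y[ky]=\pi+v_2(k)[e].
\]
This defines a homomorphism on $A(T)$. For \eqref{R2}, the only case to check is that $x$ or $x+e$ lies in $\ZZ y$, and it follows from $v_2(2k)=v_2(k)+1$. For \eqref{R3}, use the factored form: one factor vanishes if exactly one entry lies in $\ZZ y$, and both are multiples of $[e]$ if all three do. Writing $\Theta_y\alpha=s_y\alpha+\pi\,\partial_y\alpha$ defines
\[
\partial_y\colon A_3^\circ(T)\to A_2(T/y).
\]
The following is an analogue of \cite[Theorem 2.3]{Mi}.

\begin{proposition}\label{milnor}
If $\alpha\in A_3^\circ(T)$ satisfies $\partial_y\alpha=0$ for all $y\in Y-\{t\}$, then $\alpha$ is in the kernel of \eqref{realize}.
\end{proposition}

\begin{proof}
Any product of two constants lies in $\cR$. By Lemma~\ref{finite}, $\partial_t\alpha$ comes from some $\beta\in A_2^\circ(C)$. Subtracting $[t]\beta$, we may assume that all residues of $\alpha$ vanish. It then suffices to show that $\alpha$ is a combination of products of constants.

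Set $\hgt(x)=2|\deg x|$ for $x\in T_0$, and $\hgt(x)=2|\deg x|+1$ for $x\notin T_0$. Let $\Fil_h$ be the subalgebra of $A^\circ(T)$ generated by the $[x]$ of height at most $h$. Then $\Fil_1$ is generated by constants. Suppose that $\alpha\in\Fil_h$ with $h\ge2$. We will show that $\alpha\in\Fil_{h-1}$.

Let $m=\lfloor h/2\rfloor$, and let $Y_h$ be the set of elements of degree $m$ and height $h$. If $h$ and $m$ are both even, then $Y_h\subset2T$, and $\Fil_h=\Fil_{h-1}$ by \eqref{R2}. So assume that $h$ or $m$ is odd, in which case $Y_h\subset Y$. Distinct elements $y,y'$ of $Y_h$ differ by an element of $C_0$, so \eqref{R3} rewrites $[y][y']$ as $\pm[y-y']([y]-[y'])$. Therefore
\begin{equation}\label{topterm}
\alpha\equiv\sum_{y\in Y_h}[y]\beta_y\pmod{\Fil_{h-1}} .
\end{equation}
Here we take each $\beta_y$ of degree two in the exterior algebra $S$ on the symbols $[x]$ with $x\neq0,e$ and $\hgt(x)<h$. Call such elements $x$ \emph{small}. No small element lies in $\ZZ y$, so $\partial_y\alpha$ is the image of $\beta_y$ in $A_2(T/y)$, and this image is zero.

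Fix $y\in Y_h$, and let $J$ be the ideal of those $\beta\in S$ with $[y]\beta\in\Fil_{h-1}$. We must show that $\beta_y\in J$. The ideal $J$ contains the relations \eqref{R1}--\eqref{R3} among small elements. If $x$ and $x'$ are small and $x-x'=y$, then $[y]([x]-[x'])=\pm[x][x']$, so $[x]-[x']\in J$.

We list the small lifts of a nonzero class in $T/y$. A nonconstant class has two, and they differ by $y$. A constant $z\ne e$ has the lift $z$, together with $z\pm y$ if $h$ is odd and $z\notin C_0$. The class $e$ has the lifts $\pm(e+y)$ if $h$ is odd, and none if $h$ is even. So, modulo $J$, the symbol of a small element depends only on its class.

Now we check that each defining relation of $A(T/y)$ for $h$ odd, or of $A^\circ(T/y)$ for $h$ even, lifts to a relation among small elements. This is clear for \eqref{R1}.

For \eqref{R2}, choose a lift $x$ with $|\deg x|\le m/2$. Then $x$ and $x+e$ are small. The element $2x\in T_0$ has height at most $2m$, and less than $2m$ if $m$ is odd, so it too is small.

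For \eqref{R3} with no entry equal to $e$, choose lifts with $0\le\deg x<m$ and $-m<\deg x'\le0$, and set $x''=-x-x'$.

For \eqref{R3} with third entry $e$, so that $h$ is odd, take $x''=e-y\in T_0$. If the other entries are nonconstant, choose $x$ with $0<\deg x<m$. If they are constant, one of them lies in $C_0$, and we take it for $x$. In both cases $x'=-x-x''$ is small.

Thus $J$ contains the kernel of $S\to A(T/y)$ if $h$ is odd, and the kernel of $S\to A^\circ(T/y)$ if $h$ is even. In the latter case $T/y=T_0/y\oplus\ZZ e$ with $T_0/y$ of odd order. The first paragraph of the proof of Lemma~\ref{finite}, which does not use cyclicity, gives $A_2^\circ(T/y)=A_2(T/y)$. So $\beta_y\in J$ in both cases, and \eqref{topterm} completes the proof.
\end{proof}

To apply this, we need explicit elements. A \emph{chain} is a sequence $x_0,\dots,x_{k+1}$ of nonzero elements of $T_0$ with $x_{i+1}\equiv\pm x_{i-1}\pmod{\ZZ x_i}$ for $1\le i\le k$. Its \emph{sum} is $\sum_{i=0}^k[x_i][x_{i+1}]$. The terms containing an interior element $x_i$ combine to $[x_i]([x_{i+1}]-[x_{i-1}])$. So, at a point where no two consecutive $\nu(x_i)$ vanish, only the two ends contribute to the tame symbol. In the same way, if $\bar x_i=0$ in $T/y$ and its neighbors are nonzero there, then these two terms cancel under $\Theta_y$.

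\begin{theorem}\label{cubic}
Let $a,b\le q'$ be coprime odd positive integers. Then
\[
u\wedge\nu(at)\wedge\nu(bt)\in\cR\wedge V .
\]
\end{theorem}

\begin{proof}
We write $u$ also for $\sum\chi(\eta)[\eta]$, and $\equiv$ for equality after applying \eqref{realize}. The residues to be computed are all at elements $y\in T_0$ of degree prime to $2p$. For these, $Z_0=T_0/y$ is cyclic of odd order, so Lemma~\ref{finite} applies. We use two identities in $\bar\cE$. First,
\begin{equation}\label{van1}
\sum_\eta\chi(\eta)\cusp{z}{\eta}=0\qquad\text{if $p$ divides the order of $z$,}
\end{equation}
since $\chi$ sums to zero on each coset of $\mu_p$. Second, for any $z\in Z_0$, any integer $k$ and any subgroup $Z_1\subseteq Z_0$,
\begin{equation}\label{van2}
\sum_\eta\chi(\eta)\sum_{z_1\in Z_1}\cusp{z_1+k\eta}{z}=0 ,
\end{equation}
since doubling the first entry multiplies this sum by $\chi(2)^{-1}\ne1$.

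We first remove the factors of $p$. Suppose that $a=p^ka'$ with $k\ge1$ and $p\nmid a'b$. Then $\nu(at)=\sum_{\zeta\in\mu_{p^k}}\nu(a't+\zeta)$ in $V$. For $\zeta\ne0$, consider $[a't+\zeta][bt]u$. The subgroup generated by $a't+\zeta$ and $bt$ contains $\mu_p$. So if one of these elements lies in $\ZZ y$, the class $z$ of the other has order divisible by $p$. The residue is then $\pm[z]u$, whose boundary vanishes by \eqref{van1} and \eqref{van2}. By Lemma~\ref{finite} and Proposition~\ref{milnor}, we conclude that $[at][bt]u\equiv[a't][bt]u$.

We may now assume that $ab$ is prime to $2p$. Let $r$ be a prime dividing $a$, and set $x=(a/r)t$ and $x'=bt$. We claim that
\begin{equation}\label{descent}
([rx]-[x])\,u\,[x']\equiv0 .
\end{equation}
Applied repeatedly to $a$ and then to $b$, this reduces the theorem to $[t][t]=0$.

For $0\le j<r$, apply the Euclidean algorithm to the degrees of $x_0=rx$ and $x_1=jx+\eta$, and let $\theta_{j,\eta}$ be the sum of the resulting chain. We have $\theta_{0,\eta}=[rx][\eta]$. For $j\ne0$, the chain ends with $x_k\in x+\ZZ\eta$ and $x_{k+1}=\pm r\eta$. Any two consecutive terms generate a subgroup containing $\eta$, so they never vanish together. By the distribution relation for $\nu(r\eta)$, all tame symbols on $\mathbb G_m$ of
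\[
\sum_j\theta_{j,\eta}-([rx]-[x])[r\eta]-r[x][\eta]
\]
are trivial. Multiplying by $\chi(\eta)$ and summing gives
\[
\Xi:=\sum_\eta\chi(\eta)\sum_j\bigl(\theta_{j,\eta}-[rx][\eta]\bigr)\equiv(\chi(r)^{-1}-r)([rx]-[x])u .
\]
Since $\chi(r)^{-1}\ne r$, it suffices to show that $\partial_y(\Xi[x'])=0$ for $y\ne t$. This is clear unless $rx$ or $x'$ lies in $\ZZ y$. As $ab$ is prime to $2p$, this leaves $y=dt$, with $d>1$ dividing exactly one of $a$ and $b$.

If $d\mid a$, the residue is
\[
\sum_\eta\chi(\eta)\sum_j([j\bar x+\eta]-[\eta])[\bar x'].
\]
In its boundary, the terms with first entry $\bar x'$ cancel, because $\bar x\in\ZZ\bar x'$. The others vanish by \eqref{van2}, because $r\bar x=0$.

If $d\mid b$, the residue is $s_y\Xi$. For $j\neq0$, the boundary of $s_y\theta_{j,\eta}$ telescopes to
\[
\cusp{\bar x_0}{\bar x_1}-\cusp{\bar x_{k+1}}{\bar x_k}=\cusp{r\bar x}{\eta}-\cusp{r\eta}{\bar x},
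\]
where we have used $\bar x\in\ZZ r\bar x$. (If an interior $\bar x_i$ is zero, the two omitted terms would have had total boundary zero.) Subtracting the boundary of $[r\bar x][\eta]$ leaves $\cusp{\eta}{r\bar x}-\cusp{r\eta}{\bar x}$, and \eqref{van2} applies again.

In both cases the residue vanishes by Lemma~\ref{finite}. Proposition~\ref{milnor} gives \eqref{descent}.
\end{proof}

\begin{corollary}\label{W}
Let $\ell\le q'$ be an odd prime different from $p$, and set $w=\nu(\ell t)-\ell\,\nu(t)\in V$. There is an element $W\in\bigwedge^2V$ such that $W\wedge u\in\cR\wedge V$, and such that $\ell\wedge w+W$ has trivial tame symbols on $\mathbb G_m$. Here the first factor of $\ell\wedge w$ is the constant function $\ell$.
\end{corollary}

\begin{proof}
For odd $a$ with $0<a<\ell$, set $a_0=\ell$ and $a_1=a$. While $a_i>1$, let $a_{i+1}$ be the odd integer in $(0,a_i)$ congruent to $\pm a_{i-1}$ modulo $a_i$. Then $(a_it)$ is a chain ending with $t$, and consecutive $a_i$ are coprime. Let $W\in\bigwedge^2V$ be the total of the sums of these $(\ell-1)/2$ chains. The first property follows from Theorem~\ref{cubic}.

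The tame symbol of $W$ at a primitive $\ell$th root of unity $\zeta$ is $\prod_a\nu(\zeta^a)^2=\ell^2$. At $t=1$, the function $\nu(a_it)$ has a double zero with leading coefficient $-a_i^2$, so each chain contributes $\ell^{-4}$ and the total is $\ell^{2(1-\ell)}$. The other tame symbols on $\mathbb G_m$ are trivial. These are also the tame symbols of $w\wedge\ell$.
\end{proof}

\section{Triple products and even classes}\label{plus}

We return to multiplicative notation for monomials. Keep $\chi$, $u$, $F$, $\ell$ and $w$ as in Corollary~\ref{W}. For a finitely generated torsion-free group $\cV$ of units on a connected scheme over $\ZZ[1/p]$, the compatible systems of $p$-power roots of its elements give, after completion and extension of scalars, an extension
\[
0\to\OO(1)\to\tilde\cV\to\cV\otimes\OO\to0
\]
of representations of the fundamental group. We write $(a)$ for the Kummer class of a unit $a$ in $H^1(\,\cdot\,,\OO(1))$. By the \emph{leading term} of a class with coefficients in $(\Sym^2\tilde\cV)(1)$, we mean its image with coefficients in $\Sym^2(\cV\otimes\OO)(1)$.

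\begin{proposition}\label{class}
There are a group $\cV$ generated by finitely many $\nu(x)$ with $1\ne x\in T_0$, a nonempty open subset $U$ of $\mathbb G_{m,F}$ on which these are units, and a class
\[
z\in H^1(\pi_1(U),(\Sym^2\tilde\cV)(1))
\]
whose leading term is $p^k(\ell)\otimes uw+\sum_i(b_i)\otimes\beta_i$ for some $k\ge0$, $b_i\in\cV$ and $\beta_i\in\Sym^2(\cV\otimes\OO)$.
\end{proposition}

\begin{proof}
Let $V'$ be the span of $V$ and the constant $\ell$. Consider the Koszul differential
\[
d\colon V'\otimes\Sym^2V\to\textstyle\bigwedge^2V'\otimes V,\qquad
a\otimes bb'\mapsto(a\wedge b)\otimes b'+(a\wedge b')\otimes b .
\]
The image of $V\otimes\Sym^2V$ is the kernel of $\bigwedge^2V\otimes V\to\bigwedge^3V$. By Corollary~\ref{W}, there is thus a $Q_0\in V\otimes\Sym^2V$ with $dQ_0\equiv W\otimes u\pmod{\cR\otimes V}$. Set $Q=\ell\otimes uw+Q_0$. Then $dQ\in\cR'\otimes V$, where $\cR'\subset\bigwedge^2V'$ is the kernel of the tame symbols on $\mathbb G_m$.

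An element of $\cR'$ also has trivial tame symbol at $0$. Indeed, each generator of $V'$ has the same order at $0$ and at $\infty$, and the same leading coefficient up to a root of unity. The symbols at $0$ and $\infty$ are therefore equal, and they vanish by Weil reciprocity.

Let $F^+$ be the real subfield of $F$. The group $\mathcal A\simeq(\ZZ/2\ZZ)^2$ of $F(t)$ over $F^+(t+t^{-1})$ preserves $V$ and $\cR'$ and fixes $\ell$, $u$ and $w$. By averaging, we may assume that it fixes $Q$. Choose an $\mathcal A$-stable group $\cV$ large enough to contain all the units involved, and replace $V$ by $\cV\otimes E$. The group $\cV$ is torsion-free, as its elements are nonnegative on the unit circle. Write $\tilde V=\tilde\cV\otimes E$.

Let $m$ be a multiple of $2p\ell$. Let $\mathcal U^+$ be the complement, in the affine line over $\OO_{F^+}[1/m]$ with coordinate $t+t^{-1}$, of $\pm2$ and of the images of the zeros of the generators of $\cV$. For suitable $m$, the removed divisor is finite \'etale over the base. The normalization $\mathcal U$ of $\mathcal U^+$ in $F(t)$ is an \'etale cover with group $\mathcal A$, and is likewise the complement of an \'etale divisor in the affine line over $\OO_F[1/m]$. The action of $\pi_1(\mathcal U)$ on $\tilde\cV$ extends to $\Pi=\pi_1(\mathcal U^+)$.

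For any number field $F'$, Soul\'e \cite{So} proved that $H^2(\OO_{F'}[1/m],E(j))=0$ for $j\ge2$. By the Euler characteristic formula, it follows that $H^1(\OO_{F'}[1/m],E(2))=0$ if $F'$ is totally real. The points removed to form $\mathcal U^+$ have the form $\zeta+\zeta^{-1}$, so their fields of definition are totally real. The Gysin sequence now shows that $H^2(\mathcal U^+,E(3))=0$. It also shows that a class in $H^2(\mathcal U,E(2))$ is determined by its residues on the affine line. The second cohomology of the fundamental group injects into \'etale cohomology. Hence
\[
H^2(\Pi,E(3))=0,
\]
and the cup product kills $\cR'$ in $H^2(\pi_1(\mathcal U),E(2))$.

Being $\mathcal A$-invariant, $Q$ defines a class in $H^1(\Pi,(\Sym^2V)(1))$. The obstruction to lifting it to $(\Sym^2\tilde V)(1)$ lies in $H^2(\Pi,\tilde V(2))$. Since $H^2(\Pi,E(3))=0$, this group injects into
\[
H^2(\Pi,V(2))\subseteq H^2(\pi_1(\mathcal U),E(2))\otimes V .
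\]
There the obstruction is, up to sign, the image of $dQ$ under the cup product, and so it is zero. Take a lift, clear denominators, and restrict to the generic fiber $U$ of $\mathcal U$.
\end{proof}

Now suppose that $(\xi,\Phi)$ is as in Proposition~\ref{persist}, with $\xi$ even. Set $\psi=\xi\eps^{-2}$, and let $f$ be the prime-to-$p$ part of its conductor. By Lemma~\ref{nonzero}, we may choose the wild character $\chi$ so that $\chi(2)\ne1$ and
\[
\kappa_1=\kappa_u,\qquad\kappa_2=\kappa_{\psi\chi^{-1}}
\]
are both nonzero on $H_0$. Choose $h_0\in G$ fixing $s_0$ with $\kappa_1(h_0)\kappa_2(h_0)\ne0$. The group $\cZ$ acts on $\kappa_1\kappa_2$ by $\xi^{-1}$, and $\cP'=\cP_1+E\kappa_1\kappa_2$ is $\cG$-stable.

\begin{lemma}\label{normalize}
We may assume that $g\Phi(F)=\xi(g)\Phi(gF)$ for all $g\in\cG$ and $F\in\cP'$.
\end{lemma}

\begin{proof}
Twist the action on $\cP'$ by $\xi$, so that it is trivial on the line $\cP'/\cP_1$. The maps $g\Phi g^{-1}-\Phi$ on $\cP'$ are $G$-equivariant and vanish on $\cP_1$. They therefore form a cocycle of $\cZ$ with values in the finite-dimensional space $(D^*)^G=\Hom(M_{K_\infty},E)$.

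This space has no nonzero $\cZ$-invariant vector $\phi$. Indeed, $g\mapsto\phi[g]$ would be a homomorphism $\cG\to E$ that vanishes on a decomposition group at $p$. It is zero by the Kronecker--Weber theorem, and then $\phi=0$ since $\cG$ is transitive on $\Sigma$.

As $\cZ$ is abelian, our cocycle is thus the coboundary of some $c'\in(D^*)^G$. For $F\in\cP_2$, the function $(h_0-1)^2F$ is constant. Replace $\Phi(F)$ by
\[
\Phi(F)-\frac{(h_0-1)^2F}{2\kappa_1(h_0)\kappa_2(h_0)}\,c',
\]
and multiply by a power of $p$ to restore integrality.
\end{proof}

For $g\in\cG$, set
\[
F_g=(g\kappa_1-\kappa_1)(g\kappa_2-\kappa_2)\in\cP'.
\]
Each $\kappa_i$ is an eigenvector for $\cG$ modulo constants, so Lemma~\ref{normalize} gives $h\Phi(F_g)=\Phi(F_{hgh^{-1}})$ for $h\in\cG$. In particular, $g$ fixes $\Phi(F_g)$, and
\[
\Psi(g)=\Phi(F_g)[g]=\Phi(F_g)(gs_0-s_0)
\]
is a continuous class function on $\cG$.

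\begin{proposition}\label{identity}
The function $\Psi$ is identically zero.
\end{proposition}

\begin{proof}
By the Chebotarev density theorem, it suffices to treat a Frobenius element $g$ at a prime above a rational prime $\ell\nmid2Np$. Choose $q'\ge\max(q,\ell)$, and let $z$ and $k$ be as in Proposition~\ref{class}. These stay fixed while $r$ varies. Given $r$, take $n\ge r$ so large that $F\subset K_n$, that $\psi\equiv1\pmod{p^r}$ on $\Gamma_n$, that $t_{f,n}\in U$, and that specialization at $t_{f,n}$ maps $\cV$ into $\cC_n$. Write $\nu_n=\nu(t_{f,n})$.

The element $w$ specializes to $(g-\ell)\nu_n$, and $(g-\ell)u=(\chi(\ell)^{-1}-\ell)u$. Specializing $(\chi(\ell)^{-1}-\ell)z$ therefore gives a class
\[
z_n\in H^1(K_n,(\Sym^2\tilde\cC_n)(1))
\]
with leading term
\begin{equation}\label{leading}
p^k(\ell)\otimes\bigl((g-\ell)u\cdot(g-\ell)\nu_n\bigr)+\sum_i(b_i)\otimes\beta_i,\qquad b_i\in\cC_n .
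\end{equation}

We compute the residues of its conjugates $\sigma z_n$, for $\sigma\in\Gal(K_n/\QQ)$. The module $\Sym^2\tilde\cC_n$ is unramified outside $p$ over $K_n$. The kernel of its projection to $\Sym^2(\cC_n\otimes\OO)$ is an extension of copies of $\OO(1)$ by $\OO(2)$, so it has no nonzero vector fixed by a Frobenius element. Hence a residue is determined by its image under this projection. In particular, the residues at primes not dividing $p\ell$ vanish.

The operator $g-\ell$ on $\tilde\cC_n$ kills $\OO(1)$, so it defines a map $\Delta\colon\cC_n\otimes\OO\to\tilde\cC_n$ that commutes with $g$. The image of $\Delta$ is thus fixed by the Frobenius element over $K_n$, which is a power of $g$. By \eqref{leading}, the residue of $\sigma z_n$ at the prime defining $g$ must be
\begin{equation}\label{residue}
p^k\,\Delta(\sigma u)\,\Delta(\sigma\nu_n).
\end{equation}

Let $B$ be the $\cG$-module $\Sym^2\tilde\cC_n\otimes\OO_r$, with its action twisted by $\psi$. Set
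\[
v=\sum_{\sigma\in\Gal(K_n/\QQ)}\psi\chi^{-1}(\sigma)\,\sigma\nu_n\in\cC_n\otimes\OO_r ,
\]
so that $\kappa_v\equiv\kappa_2\pmod{p^r}$. The element $uv$ of $\Sym^2(\cC_n\otimes\OO_r)$ is invariant for the twisted action. Let $B_0\subseteq B$ be the inverse image of $\OO_ruv$.

We define a map from $B$ to $\cI$. For $\tilde a\in\tilde\cC_n$ lifting $a$, let $a_{\mathbb R}$ be the lift given by real roots, and let $j(\tilde a)\in\cP_1$ be the function $h\mapsto ha_{\mathbb R}-\tilde a\in\OO(1)$. It differs from $\kappa_a$ by a constant, and $j(\sigma\tilde a)=\eps(\sigma)\,\sigma j(\tilde a)$ for $\sigma\in\cG$. Now set
\[
\Phi_B\colon B\to\cI,\qquad\tilde a\tilde b\mapsto\Phi\bigl(j(\tilde a)j(\tilde b)\bigr)\bmod p^r .
\]
This map is $G$-equivariant, and by Lemma~\ref{normalize} it is $\cG$-equivariant on $B_0$. Since $j(\Delta a)=\ell(g\kappa_a-\kappa_a)$, we have
\begin{equation}\label{Fg}
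\Phi_B(\Delta(u)\Delta(v))=\ell^2\,\Phi(F_g)\bmod p^r .
\end{equation}

View $z_n$ in $H^1(K_n,B(1))$, corestrict it to $\QQ$, and let $\mathbf z\in H^1(K_1,B(1))$ be the restriction of the result. Over $K_n$, the class $\mathbf z$ becomes $\sum\psi(\sigma)\sigma z_n$. As $K_n/K_1$ is unramified outside $p$, the residues of $\mathbf z$ vanish away from $p\ell$, and by \eqref{residue} its residue at the prime defining $g$ is $p^k\Delta(u)\Delta(v)$. The same holds at every prime above $\ell$, with $g$ replaced by a conjugate.

By the projection formula, the first term of \eqref{leading} corestricts to a multiple of $(\ell)\otimes uv$. So the image of $\mathbf z$ with coefficients in $(B/B_0)(1)$ is a sum of terms $\cor_{K_n/K_1}((b)\otimes\beta)$ with $b\in\cC_n$. It is therefore inflated from a class $\mathbf b\in H^1(G_1,(B/B_0)(1))$ that is a corestriction from every $G_{n'}$. Lemma~\ref{universal} gives
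\[
\tr_1(\Phi_B)_*\delta\mathbf b=0 .
\]

Choose cocycles so that $\mathbf z$ maps to $\mathbf b$, and lift $\mathbf b$ to a normalized $B(1)$-valued cochain $\mathbf b'$ of $G_1$. Then $\mathbf b'-\mathbf z$ takes values in $B_0(1)$, its coboundary represents $\delta\mathbf b$, and its residues are those of $-\mathbf z$. Apply Lemma~\ref{reciprocity}. A prime of $K_1$ above $\ell$ of degree $d$ has Frobenius element conjugate to $g^d$, so by \eqref{Fg} it contributes $-dp^k\ell^2\Psi(g)$ to the sum. We conclude that
\[
[K_1:\QQ]\,p^k\ell^2\,\Psi(g)\equiv0\pmod{p^r}.
\]
Since $k$ is independent of $r$, we have $\Psi(g)=0$.
\end{proof}

\begin{theorem}\label{even}
No pair $(\xi,\Phi)$ as in Proposition~\ref{persist} has $\xi$ even.
\end{theorem}

\begin{proof}
Let $g\in\cG$ and $i\in\ZZ$. Then $gh_0^is_0=gs_0$, and
\[
F_{gh_0^i}=\bigl(g\kappa_1-\kappa_1-i\kappa_1(h_0)\bigr)\bigl(g\kappa_2-\kappa_2-i\kappa_2(h_0)\bigr).
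\]
So $\Psi(gh_0^i)$ is a polynomial in $i$, in which the coefficient of $i^2$ is
\[
\kappa_1(h_0)\kappa_2(h_0)\,c(gs_0-s_0).
\]
Proposition~\ref{identity} gives $c(gs_0-s_0)=0$ for all $g\in\cG$. The elements $gs_0-s_0$ generate $D$ topologically, so $c=0$, a contradiction.
\end{proof}

\section{Proof of Greenberg's conjecture in high layers}\label{greenberg}

We can now assemble the preceding results.

\begin{theorem}\label{main}
Let $p$ be an odd prime and $N$ a positive integer. There is an integer $n_0$ such that, for every $n\ge n_0$, the field $K=\QQ(\mu_{Np^n})$ satisfies Greenberg's conjecture at $p$. That is, $X_{\tilde K}$ is pseudo-null over $\zp[[\Gal(\tilde K/K)]]$.
\end{theorem}

\begin{proof}
We may assume that $p\nmid N$. By Proposition~\ref{persist} and Theorems~\ref{odd} and~\ref{even}, some $M_{L_{n_1}}$ is $R_{n_1}$-torsion. By Lemma~\ref{nonzero}, we may choose $n_0\ge n_1$ so that $H_0$ has nonzero image in $H_{n_0}$.

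Let $K=K_n$ with $n\ge n_0$, so that $L_{n_0}\subseteq\tilde K$. Set $\tilde\Gamma=\Gal(\tilde K/K)$ and $\tilde R=\zp[[\Gal(\tilde K/K_\infty)]]$. Then $\zp[[\tilde\Gamma]]=\tilde R[[\gamma-1]]$, where $\gamma$ lifts a generator of $\Gamma_n$. The module $M_{\tilde K}$ is finitely generated over $\tilde R$, and its Fitting ideal maps onto that of $M_{L_{n_1}}$, which is nonzero. So $M_{\tilde K}$ is killed by a nonzero element of $\tilde R$, and also by a monic polynomial in $\gamma-1$ over $\tilde R$. These are relatively prime, so $M_{\tilde K}$ is pseudo-null. By \eqref{Mseq}, so is $X'_{\tilde K}$.

The kernel of $X_{\tilde K}\to X'_{\tilde K}$ is a quotient of $\bigoplus_{\mathfrak p\mid p}\zp[[\tilde\Gamma/\tilde\Gamma_{\mathfrak p}]]$, where $\tilde\Gamma_{\mathfrak p}$ is the decomposition group at a prime $\mathfrak p$ of $K$. By the choice of $n_0$, and because $L_{n_0}$ is Galois over $\QQ$, each $\tilde\Gamma_{\mathfrak p}$ has rank at least $2$. So this kernel is pseudo-null as well.
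\end{proof}

When $\mu_{p^\infty}\subset\tilde K$ and all the groups $\tilde\Gamma_{\mathfrak p}$ have rank at least $2$, McCallum \cite[Corollary 14]{Mc} proved that Greenberg's conjecture is equivalent to the absence of torsion in the $p$-ramified Iwasawa module. We have just checked the hypothesis on ranks, so we obtain the following.

\begin{corollary}
For $K$ as in Theorem~\ref{main}, the Galois group of the maximal abelian pro-$p$ extension of $\tilde K$ unramified outside $p$ is torsion-free over $\zp[[\Gal(\tilde K/K)]]$.
\end{corollary}

We end with a consequence for class numbers. Deductions of this kind from Greenberg's conjecture are studied in general by Kataoka \cite{Ka}. If $p$ is irregular, the $p$-part of the class number is unbounded in the cyclotomic $\zp$-extension of $\QQ(\mu_{p^n})$. For large $n$, arbitrarily small perturbations of that extension behave differently.

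\begin{corollary}\label{bounded}
Let $p$ be any odd prime, and let $K=\QQ(\mu_{p^n})$ with $n$ sufficiently large. For every $m>n$, there are infinitely many $\zp$-extensions of $K$ that contain $\QQ(\mu_{p^m})$ and in which the $p$-part of the class number is bounded.
\end{corollary}

\begin{proof}
Take $N=1$ and $n\ge n_0$, so that $M_{L_n}$ is $R_n$-torsion and $H_n\neq0$. Choose a surjection $H_n\to\zp$ under which some annihilator of $M_{L_n}$ has nonzero image. It defines a $\zp^2$-extension $K'/K$ with $M_{K'}$ pseudo-null. Let $h$ generate $\Gal(K'/K_\infty)$, and let $\gamma$ lift a generator of $\Gamma_n$.

For $a\in p^{m-n}\zp$, the fixed field $F_a$ of $h\gamma^a$ is a $\zp$-extension of $K$ containing $K_m$. The unique prime above $p$ is totally ramified in it. By \eqref{Mseq}, we have $X'_{F_a}=M_{K'}/(h\gamma^a-1)$, and similarly for each layer of $F_a$.

If $X'_{F_a}$ is infinite, then $h\gamma^a-1$ lies in one of the finitely many nonmaximal primes in the support of $M_{K'}$. No such prime can serve for two values of $a$. Otherwise it would also contain some $\gamma^{p^k}-1$, and the $k$th layer of $F_a$ would have infinite class group. So $X'_{F_a}$ is finite for all but finitely many $a$.

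For these $a$, the kernel of $X_{F_a}\to X'_{F_a}$ is procyclic of finite index, with trivial Galois action. It is finite, because the coinvariants of $X_{F_a}$ form the $p$-class group of $K$. Thus $X_{F_a}$ is finite, and it surjects onto the $p$-class group of every layer.
\end{proof}

\end{document}
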